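# Stable coherent cohomology and deformation theory of moduli spaces of sheaves on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a moduli space of semistable sheaves of rank $r\ge2$ with fixed determinant on an arbitrary smooth projective complex surface $S$. In any fixed range of degrees, and for large $c_2$, we compute Ext groups between tensor products of tautological complexes on $M$. As an application we obtain the Narasimhan–Ramanan theorem for surfaces: if $S$ is of general type, then $M$ has the same deformations as $S$. If $S$ is regular, then $M$ has the same deformations as the Hilbert schemes of points on $S$. For every $S$, the cohomology of polyvector fields on $M$ stabilizes to that of the Hilbert schemes.

## 1. Introduction

### 1.1. Moduli spaces of sheaves

Let $S$ be a smooth connected projective complex surface with canonical bundle $\omega$. Fix an ample divisor $H$, an integer $r\ge2$ and a line bundle $\Lambda$. Let $M_c$ be the Gieseker moduli space of semistable sheaves of rank $r$, determinant $\Lambda$ and second Chern class $c$. We ask how the coherent cohomology and the deformations of $M_c$ are determined by $S$. Here is what is known in neighbouring situations.

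- *Curves* (Narasimhan–Ramanan [NR]). For coprime rank and degree, the moduli space of stable bundles with fixed determinant has the same deformations as the curve.
- *Deformations in rank one* (Fantechi [Fa]). For $n\ge2$ one has $\operatorname{Def}(\operatorname{Hilb}^nS)\cong\operatorname{Def}(S)$, provided that
$$H^0(S,\wedge^2T_S)=0\quad\text{and}\quad H^0(S,T_S)\otimes H^1(S,\mathcal O_S)=0.\tag{1.1}$$
Hitchin [Hi] showed that Poisson structures on $S$ give further deformations.
- *Twisted Hodge groups in rank one* (Fu [Fu], following Belmans–Fu–Krug [BFK]). The groups $H^q(\operatorname{Hilb}^nS,\Omega^p\otimes L_n)$ are known for every line bundle $L$ on $S$. They include the cohomology of all polyvector fields.
- *Fourier–Mukai functors in rank one.* If $p_g=q=0$, the universal ideal sheaf defines a fully faithful functor (Krug–Sosna [KS]), from which the tangent cohomology can be recovered [BFR]. For K3 surfaces see [Ad, MM].
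- *Higher rank.* For large $c$, the space $M_c$ is irreducible and generically smooth [GL, OG]. Its first two Betti numbers in rank two were computed by Li [Li]. For small $c$, the analogue of the Krug–Sosna theorem fails already on $\mathbb P^2$ [Re, BBFPR].

The proofs in rank one compare $\operatorname{Hilb}^nS$ with $S^n$, and this comparison is unavailable in higher rank. To our knowledge even $H^1(M_c,T)$ was unknown for a general surface. The goal of this paper is to establish the higher rank theory for every surface, when $c$ is large.

### 1.2. Main result: tautological complexes

Let $M_c^\circ\subset M_c$ be the open set of slope-stable sheaves $E$ with $H^0(\mathcal End_0(E^{**})\otimes\omega)=0$. It is smooth, and the codimension of its complement tends to infinity with $c$. When $M_c$ is smooth, it can replace $M_c^\circ$ in the statements about Hodge groups and polyvector fields below.

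Let $\mathcal M_c\to M_c^\circ$ be the $\mu_r$-gerbe of pairs $(E,\det E\cong\Lambda)$, with universal sheaf $\mathcal U$ on $S\times\mathcal M_c$. Put
$$\Phi(A)=\mathbf R\pi_{M*}(\mathcal U\otimes\pi_S^*A),\qquad \mathcal U_x=\Phi(\mathcal O_x).$$
Tensor products, pullbacks and the dual $^\vee$ are derived throughout.

**Theorem 1.1.** *Fix $a\ge b\ge0$ and $d$. There is $c_0$ such that the following holds in cohomological degrees $\le d$, for all $c\ge c_0$ and all coherent sheaves $A_1,\dots,A_b,B_1,\dots,B_a$ on $S$.*

1. *$H^*(\mathcal M_c,\mathcal O)\cong\wedge^\bullet H^1(S,\mathcal O_S)\otimes\operatorname{Sym}^\bullet H^2(S,\mathcal O_S)$.*
2. *If $a>b$, then $\operatorname{Ext}^*\big(\bigotimes_j\Phi(A_j),\bigotimes_i\Phi(B_i)\big)=0$.*
3. *If $a=b$, the natural map*
$$H^*(\mathcal M_c,\mathcal O)\otimes\bigoplus_{\sigma\in\mathfrak S_a}\bigotimes_j\operatorname{Ext}^*_S(A_j,B_{\sigma(j)})\longrightarrow\operatorname{Ext}^*\Big(\bigotimes_j\Phi(A_j),\bigotimes_i\Phi(B_i)\Big)$$
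*is an isomorphism.*

In particular, if $p_g=q=0$, then $\Phi$ is fully faithful in degrees $\le d$.

The main ingredient is a vanishing theorem of Kodaira type. A *monomial of length $n$* is a tensor product of $n$ complexes of the form $\mathcal U_x$ or $\mathcal U_x^\vee$. Its *support* is the set of points $x$ that occur.

**Theorem 1.2.** *Let $\alpha\in K_0(S)$ have rank zero and $c_1(\alpha)\cdot H>0$, and put $\lambda=\det\Phi(\alpha)$. Given $n$ and $d$, for $c\gg0$ we have*
$$H^i(\mathcal M_c,\mathcal F\otimes\lambda)=0$$
*for all $i\le d$ and all monomials $\mathcal F$ of length $n$.*

We do not assume that $\lambda^{-1}$ is nef. In our application, $c_1(\alpha)$ is the class of a $(-1)$-curve.

### 1.3. Application I: deformation theory

We write $\operatorname{Def}$ for the deformation functor on Artin rings.

**Theorem 1.3** (Narasimhan–Ramanan theorem for surfaces). *For every $q$ and $c\gg0$ there is a canonical isomorphism*
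$$H^q(M_c^\circ,T)\cong\bigoplus_{i+j=q}H^i(M^\circ_c,\mathcal O)\otimes\big(H^j(S,T_S)\oplus H^{j-1}(S,\wedge^2T_S)\big).\tag{1.2}$$
*In particular $H^0(M_c^\circ,T)\cong H^0(S,T_S)$, and*
$$H^1(M_c^\circ,T)\cong H^1(S,T_S)\ \oplus\ H^0(S,T_S)\otimes H^1(S,\mathcal O_S)\ \oplus\ H^0(S,\wedge^2T_S).$$
*Moreover, for $c\gg0$ the projective variety $M_c$ has the following properties.*

1. *There is a natural morphism $\operatorname{Def}(S)\to\operatorname{Def}(M_c)$. It is an isomorphism if and only if (1.1) holds. In particular it is an isomorphism for every surface of general type.*
2. *If $H^1(S,\mathcal O_S)=0$, then $\operatorname{Def}(M_c)\cong\operatorname{Def}(\operatorname{Hilb}^nS)$ for every $n\ge2$.*

There is no coprimality hypothesis, and $M_c$ may be singular.

### 1.4. Application II: polyvector fields and differential forms

**Theorem 1.4.** *Fix $p$ and $q$. For $c\gg0$ and $n\gg0$,*
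$$h^q(M_c^\circ,\wedge^pT)=h^q(\operatorname{Hilb}^nS,\wedge^pT),\qquad h^q(M_c^\circ,\Omega^p)=h^q(\operatorname{Hilb}^nS,\Omega^p).$$
*These numbers are the coefficients of $x^py^q$ in*
$$\prod_{\substack{k\ge1,\ 0\le i,j\le2\\(k,i,j)\ne(1,0,0)}}\big(1-(-1)^{i+j}x^{i+k-1}y^{j+k-1}\big)^{-(-1)^{i+j}h_k^{i,j}},\tag{1.3}$$
*with $h_k^{i,j}=h^j(S,\wedge^iT_S\otimes\omega^{1-k})$ and $h^{i,j}_k=h^{i,j}(S)$ respectively.*

For smooth $M_c$, the second equality is the stabilization predicted by Coskun and Woolf [CW].

### 1.5. Method of proof

To prove Theorem 1.2, we cover $\mathcal M_c$ by spaces of elementary modifications along curves. These spaces are fibred in Quot schemes, on which $\mathcal F$ is constant and $\lambda$ is negative. Families of this kind go back to O'Grady [OG], and the negativity comes from Fulton–Lazarsfeld [FL]. The covering is not proper, so vanishing does not descend directly. We therefore use several curves at once, of very different degrees, and descend along a complex of curves in general position. This device is borrowed from homological stability [vdK].

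Next we apply Theorem 1.2 to a blow-up of $S$, a comparison suggested by [NY]. This gives a Lefschetz theorem for the Hecke correspondence at a general point $z$ (for these correspondences see [Ne]). The resulting map from $\mathcal M_{c+1}$ to $\mathcal M_c$ on cohomology is independent of $z$. Theorem 1.1 follows by moving $z$ into the support of the monomial.

## 2. Sheaves with large second Chern class

### 2.1. Good sheaves

We may assume that $H$ is very ample. A sequence of loci in our moduli spaces is *negligible* if its codimension tends to infinity with $c$. A sequence of complexes is *asymptotically zero* if, for each $d$, its cohomology vanishes in degrees $\le d$ for $c\gg0$. An *asymptotic isomorphism* is a morphism with asymptotically zero cone. When points of $S$ are involved, we require these bounds to be uniform in the points.

**Definition 2.1.** A torsion-free sheaf $E$ of rank $r$ is *$m$-good* if $\mu(E')<\mu(E)-mH^2$ for all subsheaves $E'$ with $0<\operatorname{rk}E'<r$, and $H^0(\mathcal End_0(E^{**})\otimes\omega(mH))=0$.

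This is an open condition, and it depends only on $E^{**}$. The stack $\mathcal M_c$ parametrizes the $0$-good sheaves. Comparing slopes and poles of endomorphisms gives the following.

$$\begin{gathered}\text{Let }E(-C)\subset B\subset E\text{ with }C\in|m'H|.\\ \text{If one of }B,E\text{ is }(m+m')\text{-good, the other is }m\text{-good.}\end{gathered}\tag{2.1}$$

For $F$ locally free, the scheme $\operatorname{Quot}(F,\ell)$ of quotients of length $\ell$ is irreducible of dimension $(r+1)\ell$. The quotients supported at one given point form a locus of dimension $r\ell-1$ [EL].

**Theorem 2.2** (Gieseker–Li, O'Grady; [OG, Theorems A, B, D], [HL, Chapter 9]).

1. *For $c\gg0$, $M_c$ is irreducible of the expected dimension $2rc+\mathrm{const}$.*
2. *For each $m$, the sheaves that are not $m$-good are negligible in the stack of semistable sheaves.*
3. *For each $d$ and $c\gg0$, every closed subvariety of $M_c$ of codimension $\le d$ contains a sheaf that is not locally free.*

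The references state (2) with endomorphisms of $E$ in place of $E^{**}$. Our version follows by applying theirs to $E^{**}$, since $r+1<2r$.

Let $\mathcal M_c^\ell$ be the stratum where $E^{**}/E$ has length $\ell$. It is fibred over $\mathcal M^0_{c-\ell}$ in the schemes $\operatorname{Quot}(F,\ell)$, so it has codimension $(r-1)\ell$.

**Lemma 2.3.** *Fix $d$ and $n\ge1$. For $c\gg0$, every irreducible closed $Z\subset\mathcal M_c$ of codimension $\le d$ meets $\mathcal M_c^\ell$ for some $n\le\ell\le n+d$. Each component of the intersection has codimension $\le d$ in $\mathcal M_c^\ell$.*

*Proof.* The second assertion holds because $\mathcal M_c$ is smooth.

By Theorem 2.2(3), the closure of $Z$ in the semistable stack contains sheaves that are not locally free. They form a determinantal locus, of codimension $\le r-1$ in this closure. By Theorem 2.2(2), a general point of that locus lies in $\mathcal M_c$, and by counting dimensions it has $1\le\ell\le d+1$.

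Now suppose that $Z$ meets $\mathcal M_c^\ell$ with $\ell<n$. The double duals of the sheaves in the intersection sweep out a locus of codimension $\le d$ in $\mathcal M_{c-\ell}$. By the first step, its closure contains a sheaf $F\in\mathcal M_{c-\ell}^{\ell'}$ with $1\le\ell'\le d+1$. The relative Quot scheme is proper, so $Z$ contains a subsheaf of $F$ of colength $\ell$. Thus $Z$ meets $\mathcal M_c^{\ell+\ell'}$, and we iterate. ∎

### 2.2. Cohomology in low degrees

Consider perfect complexes of bounded Tor-amplitude on $T\times\mathcal M_c$, with $T$ a fixed smooth variety. We use two standard facts [SGA2, III and VIII]. Removing a negligible closed locus from $\mathcal M_c$ does not change their cohomology in a fixed range of degrees, for $c\gg0$. Their direct images on $T$ are coherent in such a range.

**Lemma 2.4.** *Let $Y$ be a smooth variety of dimension $t$, and $K$ a bounded complex of quasi-coherent sheaves on $Y$.*

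1. *If $K\otimes k(y)$ lies in degrees $\ge n-\dim\mathcal O_{Y,y}$ for every scheme point $y$, then $K$ lies in degrees $\ge n$.*
2. *If $\mathcal H^i(K)$ is coherent for $i\le n$, and $K\otimes k(y)$ lies in degrees $>n-t$ for every closed point $y$, then $K$ lies in degrees $>n-t$.*

*Proof.* (1) Let $y$ be an associated point of the lowest nonzero $\mathcal H^i(K)$. Then $\operatorname{Ext}^i(k(y),K_y)\ne0$. Since $\mathbf R\mathrm{Hom}(k(y),K_y)\cong K\otimes k(y)[-\dim\mathcal O_{Y,y}]$, we get $i\ge n$.

(2) The fibres of $\tau_{\le n}K$ also lie in degrees $>n-t$. Take a minimal free resolution of $\tau_{\le n}K$ at each closed point. ∎

## 3. Elementary modifications along curves

### 3.1. Free quotients

Take $k$ so large that $H^i(S,\mathcal O(jkH))=0$ for all $i,j>0$. Put $L=3kH$ and $N=k^2H^2$, and let $g$ be the genus of the smooth curves in $|L|$. There is a unique integer $e$ such that
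$$s:=re+N-\Lambda\cdot L-(r-1)(g-1)\quad\text{satisfies}\quad 2r-2\le s\le3r-3.$$

A *$k$-quotient* of $E\in\mathcal M_c$ is a quotient $v\colon E\twoheadrightarrow Q$, where $Q$ is a line bundle of degree $e$ on a smooth curve $C\in|L|$. It defines a curve $\Gamma_v\subset\mathbb P(E)$ in the space of one-dimensional quotients of fibres of $E$. With $B=\ker v$, Riemann–Roch gives
$$\chi(E,Q)=s-N+1-g,\qquad g-1-\chi(Q,B)=N-s-(r-1)K_S\cdot L.\tag{3.1}$$

Let $V\to\mathcal M_c$ be the space of $k$-quotients. Since $\mathbf R\mathrm{Hom}(E,Q)$ has amplitude $[0,1]$, the space $V$ is locally the zero locus of a section of a vector bundle on a smooth $\mathcal M_c$-space. Its expected relative dimension is
$$\delta=\dim|L|+g-1+\chi(E,Q)=\dim|L|+s-N.$$
Put $\mathcal N=\mathcal Hom(B,Q)$. The tangent space $T_v$ of the fibre $V_E$ consists of the sections of $\mathcal N$ whose image in $H^0(\mathcal O_C(C))$ comes from $H^0(S,L)$.

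**Definition 3.1.** The quotient $v$ is *free* if $B$ is locally free along $C$, $\dim T_v=\delta$, and $T_v$ generates $\mathcal N$.

Freeness is open, and it depends only on $E$ near $C$. The morphism $V\to\mathcal M_c$ is smooth at free quotients.

**Lemma 3.2.** *Let $v$ be free, and let $W\subset\mathbb P(E)$ be closed of dimension $\le r-1$. A general deformation $v'$ of $v$ in $V_E$ is free and satisfies $\Gamma_{v'}\cap W=\emptyset$.*

*Proof.* A point $\xi\colon E\to\mathcal O_x$ lies on $\Gamma_{v'}$ exactly when it kills $\ker v'$. Near a free solution $v'$, this is the vanishing of a section of a bundle of rank $r$. Its derivative is the surjection $T_{v'}\to\mathcal N|_x$. So each $\xi\in W$ imposes $r$ conditions. ∎

In particular, the curve $C$ can be moved off any finite set of points at which $E$ is locally free.

### 3.2. Existence of free quotients

For $F$ locally free and $\xi\in\mathbb P(F)^N$ lying over distinct points, let $F_\xi$ be the kernel of the corresponding quotient of length $N$.

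**Lemma 3.3.** *For $F\in\mathcal M_c^0$ outside a negligible locus, and for general $\xi$, the sheaf $F_\xi$ has a free $k$-quotient.*

*Proof.* Let $Z$ be a transverse intersection of two curves in $|kH|$. By the Koszul resolution, $I_Z(L)$ is globally generated and has no $H^1$. Let $C\in|L|$ be a smooth curve containing $Z$. Consider the bundles $G$ on $C$ with determinant $\Lambda|_C$ that fit in a sequence
$$0\to K_0\to G\to Q(Z)\to0,\qquad \deg Q=e,\qquad H^1(K_0^\vee\otimes Q(-x))=0\ \text{ for all }x\in C.$$
Here $\chi(K_0^\vee\otimes Q)=s$. Such a quotient is unobstructed, so these bundles form an open set $\Omega_C$.

This set is nonempty. Take a split sequence in which $K_0^\vee\otimes Q$ is a sum of general line bundles with $\chi\ge2$, and choose $Q$ so as to obtain the required determinant. Since the stack of bundles with fixed determinant is irreducible, $\Omega_C$ is dense.

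Choose $t$ distinct such curves $C$. On the $3kt$-good locus of $\mathcal M_c^0$, restriction to these curves is a smooth map to the product of their stacks of bundles. So the $F$ for which no restriction lies in $\Omega_C$ have codimension $\ge t$ there. As $t$ is arbitrary, we may assume that $F|_C\in\Omega_C$ for some $C$.

Let $E$ be the kernel of $F\to Q(Z)|_Z$. It has the quotient $v\colon E\to Q$, whose kernel $B=\ker(F\to Q(Z))$ is locally free. We have exact sequences
$$0\to K_0^\vee\otimes Q\to\mathcal N\to\mathcal O_C(C-Z)\to0,$$
$$0\to H^0(K_0^\vee\otimes Q)\to T_v\to H^0(I_Z(L))/\mathbb C\to0.$$
Hence $\dim T_v=s+\dim|L|-N=\delta$, and $T_v$ generates $\mathcal N$. So $v$ is free. Having a free quotient is an open condition on $\xi$, which proves the lemma. ∎

Call $E$ *$(k,b)$-rich* if every set of at most $b$ points of $S$ is missed by the curve of some free $k$-quotient of $E$. This is an open condition, because $S^b$ is proper.

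**Proposition 3.4.** *For fixed $k$ and $b$, the sheaves that are not $(k,b)$-rich are negligible.*

*Proof.* Suppose that for arbitrarily large $c$ they have a component $Z$ of codimension $\le d$. Apply Lemma 2.3 with $n=2d+(b+d+1)N$. We find $F$ satisfying Lemma 3.3 such that $Z$ meets $\operatorname{Quot}(F,\ell)$ in a component $Z'$ of codimension $\le d$.

Quotients supported at $t$ points have codimension $\ell-t$. So a general $E\in Z'$ has at least $\ell-2d$ singular points of length one. After ordering them, they sweep out a subvariety of codimension $\le d$ in $\mathbb P(F)^{\ell-2d}$.

Form $b+d+1$ disjoint groups of $N$ of these points. At most $d$ groups can lie outside the dense open set of Lemma 3.3. Given a set $P$ of at most $b$ points, one of the remaining groups, say $\xi$, is disjoint from $P$.

By Lemma 3.2, $F_\xi$ has a free quotient whose curve misses $P$ and the other singular points of $E$. Since $E=F_\xi$ near this curve, it is also a free quotient of $E$. Thus $E$ is rich, a contradiction. ∎

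### 3.3. Several curves

**Lemma 3.5.** *Let $Q=\bigoplus Q_i$ be a sum of line bundles on distinct smooth curves $C_i$, with $\sum C_i\in|mH|$. Let $\mathcal Y$ be the stack of torsion-free sheaves $E$ of rank $r$ and fixed determinant, with a surjection $E\to Q$ whose kernel $B$ is $(m+m')$-good.*

*Then $\mathcal Y$ is smooth of the expected dimension $\chi(\mathcal O_S)-\chi(E,B)$. If $C\in|m'H|$ is another smooth curve, then $B|_C$ defines a smooth morphism from $\mathcal Y$ to the stack of coherent sheaves on $C$ with fixed determinant.*

*Proof.* The tangent and obstruction spaces are $H^1(\mathcal T)$ and $H^2(\mathcal T)$, where $\mathcal T$ is the fibre of the trace $\mathbf R\mathcal Hom(E,B)\to\mathcal O_S$. By Serre duality,
$$H^2(\mathcal T(-m'H))^*=H^0\big((\mathcal Hom(B,E)/\mathcal O_S)\otimes\omega(m'H)\big).$$
Since $r\ge2$, a scalar with a pole along $C_i$ does not send $B$ into $E$. Hence $\mathcal Hom(B,E)/\mathcal O_S$ embeds in $\mathcal End_0(B^{**})(mH)$, and the group vanishes. The same argument gives $H^2(\mathcal T)=0$, which proves the first claim.

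The map $H^1(\mathcal T)\to H^1(\mathcal T|_C)$ is therefore onto. As $B|_C\to E|_C$ is injective and $C$ is a smooth curve, $\operatorname{Ext}^1_C(E|_C,B|_C)\to\operatorname{Ext}^1_C(B|_C,B|_C)$ is onto. It preserves traces, so the second claim follows. ∎

## 4. The vanishing theorem

We prove Theorem 1.2. Let $\Sigma$ be the support of $\mathcal F$, and put $\mathcal G=\mathcal F\otimes\lambda$. This complex has Tor-amplitude in $[-n,n]$.

### 4.1. The diagram of modifications

Define $u_{-1}=1$ and $u_p=(p+1)(u_{p-1}+1)+1$, and put $R=u_{d+n}$. We call $1,\dots,R$ *colours*. Choose $k_1<\dots<k_R$ successively, with associated data $L_j,N_j,g_j,e_j,s_j$, so that
$$N_j-s_j-(r-1)K_S\cdot L_j-\sum_{i<j}L_i\cdot L_j>d+n.\tag{4.1}$$
This is possible because $N_j$ is quadratic in $k_j$ and the other terms are at most linear. These choices are independent of $c$ and $\Sigma$.

For a nonempty set $I$ of colours, put $m_I=\sum_{i\in I}3k_i$. Let $X_I$ be the stack of sheaves $E\in\mathcal M_c$ together with $k_i$-quotients $E\to Q_i$ for $i\in I$, such that:

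- (a) the curves $C_i$ miss $\Sigma$;
- (b) the map $E\to\bigoplus_{i\in I}Q_i$ is surjective;
- (c) its kernel $B$ is $2m_I$-good.

By (2.1), forgetting quotients defines maps $X_I\to X_J$ for $\emptyset\neq J\subset I$.

**Proposition 4.1.** *We have $H^i(X_I,\mathcal G)=0$ for $i\le d$.*

*Proof.* Let $j=\max I$ and $E'=\ker(E\to Q_j)$. Let $Y_I$ be the stack parametrizing the curve $C_j$, the sheaf $E'$ of determinant $\Lambda(-C_j)$, and the quotients $E'\to Q_i$ for $i\ne j$. We impose (a), (b) and (c) on these data, the kernel being again $B$.

There is a morphism $f\colon X_I\to Y_I$, and $\mathcal F$ is a pullback under $f$ by (a). By Lemma 3.5 and (3.1), both stacks are smooth, and the difference of their dimensions is
$$\rho=g_j-1-\chi(Q_j,B)=N_j-s_j-(r-1)K_S\cdot L_j-\sum_{i\in I\setminus j}L_i\cdot L_j>d+n.$$
It suffices to prove that $\mathbf Rf_*\lambda$ lies in degrees $\ge\rho$.

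*Step 1: the fibres.* Put $C=C_j$ and $G=B(C)|_C$. A point of $X_I$ over a given point of $Y_I$ is the same as an invertible subsheaf $Q_j\subset G$ of degree $e_j$. Indeed, its preimage in $B(C)$ is a torsion-free extension $E_j$ of $Q_j$ by $B$, and $E=E'\oplus_BE_j$. This sheaf is torsion-free because the curves are distinct, and it is $0$-good by (2.1).

*Step 2: a Koszul resolution.* Work on a small étale chart $Y$ of $Y_I$. Let $J$ be the relative Picard scheme of $C$ in degree $e_j$, with a Poincaré bundle $\mathcal P$ normalized along a section. Let $\Delta$ be a sum of many disjoint sections of $C$, along which $G$ is locally free. Pushing forward to $J$ gives vector bundles
$$V_0=\pi_{J*}(\mathcal P^{-1}\otimes G(\Delta)),\qquad V_1=\pi_{J*}(\mathcal P^{-1}\otimes G(\Delta)|_\Delta).$$
In the bundle of lines in $V_0$, let $P$ be the open set of injective maps. Then $X_I|_Y$ is the zero scheme of a section of $V_1(1)$ on $P$. This section is regular, because $\rho=\dim(P/Y)-\operatorname{rk}V_1$.

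The universal $Q_j$ is $\mathcal P(-1)$. So, up to a pullback from $Y$, the bundle $\lambda$ is the restriction of $\nu(-l)$. Here $l=L_j\cdot c_1(\alpha)>0$, and $\nu$ is a line bundle on $J$ that is numerically trivial on fibres. On each fibre of $J$, the bundle $V_1$ is a sum of numerically trivial line bundles.

By the Koszul resolution, it remains to show that the direct image on $Y$ of each $\wedge^tV_1^\vee\otimes\nu(-l-t)$ lies in degrees $\ge\dim(P/Y)$.

*Step 3: Kodaira vanishing.* Let $y$ be a geometric point of $Y$. Write $G_y=G_0\oplus G_1$, with $G_0$ locally free and $G_1$ torsion of length $\ell(y)$. Accordingly $V_0=V'\oplus V''$ on $J_y$. The bundle $V''$ is an iterated extension of numerically trivial line bundles.

The dual of $V'$ is ample. To see this, embed $G_0(\Delta)$ in a sum of line bundles of large degree. Then $V'$ becomes a subbundle of a sum of Picard bundles, whose duals are ample [FL; ACGH, VII.2].

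The fibre $P_y$ is the total space of $V''(1)$ over the projective bundle $P'$ of lines in $V'$. The pushforward of $\mathcal O_{P_y}$ to $P'$ is $\bigoplus_{m\ge0}\operatorname{Sym}^m(V''^\vee)(-m)$. So the pushforward of each Koszul term is a direct sum of bundles filtered by anti-ample line bundles. By Kodaira vanishing, its cohomology lies in degrees
$$\ge\dim P'=\dim(P/Y)-\ell(y).$$

In the stack of coherent sheaves of rank $r$ on a curve, torsion of length $\ell$ occurs in codimension $r\ell$. By Lemma 3.5, it follows that $\ell(y)\le\dim\mathcal O_{Y,y}$. Lemma 2.4(1) finishes the proof. ∎

### 4.2. Descent

Put $m=m_{\{1,\dots,R\}}$ and $b=n+R^2L_R^2$. Let $\mathcal M'\subset\mathcal M_c$ be the locus of sheaves that are $3m$-good and $(k_i,b)$-rich for every colour $i$. Its complement is negligible by Theorem 2.2 and Proposition 3.4. Let $X'_I$ be the part of $X_I$ over $\mathcal M'$. There condition (c) is automatic.

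**Proposition 4.2.** *On the big étale site of $\mathcal M'$, the alternating complex of free abelian sheaves*
$$\cdots\to\bigoplus_{|I|=2}\mathbb Z[X_I']\to\bigoplus_{|I|=1}\mathbb Z[X'_I]\to\mathbb Z\to0,$$
*with $I$ placed in homological degree $|I|-1$, is exact in degrees $\le d+n$.*

*Proof.* We check this on a strictly henselian local scheme $T\to\mathcal M'$ with residue field $\mathbb C$. Let $E$ be the sheaf at its closed point. The stalk is the augmented chain complex of a simplicial complex. Its vertices are the quotients over $T$, of any colour, that satisfy (a). A set of vertices of distinct colours is a simplex if it satisfies (b) at the closed point.

We claim that for any set of fewer than $R$ vertices there is a further vertex $v$ whose join with every simplex on this set is a simplex.

Choose an unused colour. At the closed point, let $P$ consist of $\Sigma$ and the points lying on two distinct curves of the given vertices. Then $|P|\le b$, so $E$ has a free quotient $v$ of the chosen colour whose curve misses $P$. By Lemma 3.2, we may assume that $\Gamma_v$ is disjoint from $\Gamma_w$ for every given vertex $w$.

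Each point of the new curve lies on at most one curve of any given simplex, and there the two quotients are distinct. So (b) holds for the joins. Finally $v$ lifts to $T$, since $V\to\mathcal M_c$ is smooth at $v$. This proves the claim.

We now build a contracting homotopy $h$ by induction on the dimension $p\le d+n$ of a simplex $\tau$, starting with the empty simplex. We arrange that $h(\tau)$ involves at most $u_p$ vertices. The cycle $\tau-h(\partial\tau)$ involves at most $u_p-1<R$ vertices. Take $v$ as in the claim and set $h(\tau)=v*(\tau-h(\partial\tau))$. ∎

*Proof of Theorem 1.2.* Apply $\mathbf R\mathrm{Hom}(-,\mathcal G)$ to the complex of Proposition 4.2. We find that $H^i(\mathcal M',\mathcal G)\to H^i(X'_\bullet,\mathcal G)$ is injective for $i\le d$, where the target is the total cohomology of the diagram. For $c\gg0$, so is the composite
$$H^i(\mathcal M_c,\mathcal G)\to H^i(\mathcal M',\mathcal G)\to H^i(X'_\bullet,\mathcal G).$$
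This composite factors through $H^i(X_\bullet,\mathcal G)$, which vanishes by Proposition 4.1. ∎

## 5. Hecke correspondences

### 5.1. Basic properties

Let $\mathcal Z_z$ parametrize inclusions $E'\subset E$ with $E\in\mathcal M_c$ and $E/E'\cong\mathcal O_z$. It has projections $p_-$ to $\mathcal M_c$ and $p_+$ to $\mathcal M_{c+1}$, and it carries the line bundle $\mathcal L=E/E'$. Let $\partial_z$ be the reduced locus of sheaves that are not locally free at $z$.

**Lemma 5.1.** *The stack $\mathcal Z_z$ is smooth, $\partial_z$ has rational singularities, and $\mathbf Rp_{+*}\mathcal O=\mathcal O_{\partial_z}$. Moreover,*
$$\mathbf Rp_{-*}\mathcal L^j\cong\begin{cases}\operatorname{Sym}^j\mathcal U_z&j\ge0,\\0&-r<j<0,\\(\operatorname{Sym}^{-j-r}\mathcal U_z)^\vee[1-r]&j\le-r.\end{cases}$$

*Proof.* Extend a minimal presentation $0\to\mathcal O^m\to\mathcal O^{m+r}\to E\to0$ near $z$ to the universal sheaf, and evaluate it at $z$. This gives a local map from the moduli stack to a space of matrices. It is smooth, because $\operatorname{Ext}^1(E,E)_0\to H^0(\mathcal Ext^1(E,E))$ is onto: its cokernel lies in $H^2(\mathcal End_0(E^{**}))=0$.

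Thus $\partial_z$ is locally the smooth pullback of the variety of non-injective matrices. The map $p_+$ is the pullback of its resolution by lines in the kernel. The first assertions are then Kempf's theorem [Ke].

Likewise, $\mathcal Z_z=\mathbb P(\mathcal U_z)$ is cut out of a projective bundle by a regular section. The Koszul complex gives the formula for $j>-r$. The remaining cases follow by duality, since $\omega_{p_-}\cong\mathcal L^{-r}\otimes\det\mathcal U_z$ and $\det\mathcal U_z$ is trivial. ∎

**Theorem 5.2** (Lefschetz theorem). *Fix $z$ and $n$. For monomials $\mathcal F$ of length $n$ whose support misses $z$, the map*
$$\mathbf R\Gamma(\mathcal M_{c+1},\mathcal F)\to\mathbf R\Gamma(\mathcal Z_z,p_+^*\mathcal F)=\mathbf R\Gamma(\mathcal M_c,\mathcal F)$$
*is an asymptotic isomorphism.*

By Lemma 5.1, we have to show that $\mathbf R\Gamma(\mathcal M_c,\mathcal F\otimes I_{\partial_z})$ is asymptotically zero.

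### 5.2. Sheaves on the blow-up

Let $\varpi\colon\tilde S\to S$ be the blow-up of $z$, with exceptional curve $D$. Put $H_t=2\varpi^*H-tD$ for $0\le t\le1$. Let $\tilde{\mathcal M}_c$ be the stack of $0$-good sheaves for $(\tilde S,H_1,\varpi^*\Lambda)$.

Let $\mathcal N_c$ be the stack of torsion-free sheaves $E$ on $\tilde S$, with the same invariants, such that $(\varpi_*E)^{**}$ is $0$-good on $S$. This condition is constructible. It is stable under generization, as one sees by taking the reflexive hull of the pushforward over a discrete valuation ring. So it is open.

For $E\in\mathcal N_c$, the sheaf $\mathcal End_0(E^{**})\otimes\omega_{\tilde S}$ has no sections over $\tilde S\setminus D$. Hence $\mathcal N_c$ is smooth, and restriction to $D$ is a smooth morphism to the stack $\mathcal Coh$ of sheaves of rank $r$ and degree $0$ on $\mathbb P^1$.

**Lemma 5.3.** *The stack $\mathcal N_c$ is separated and of finite type. The complement of $\mathcal N_c\cap\tilde{\mathcal M}_c$ is negligible in each of the two stacks.*

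*Proof.* A sheaf lying in just one of the two stacks is of one of two kinds.

*First kind: $E$ is strictly slope-semistable for some $H_t$.* Write $0\to E_1\to E\to E_2\to0$, with $E_i$ semistable of rank $r_i$ and of equal slope. Put $\xi=c_1(E_2)/r_2-c_1(E_1)/r_1$, and let $\Delta=\frac1r(c_2-\frac{r-1}{2r}c_1^2)$ denote the discriminant. Then
$$r\Delta(E)=r_1\Delta(E_1)+r_2\Delta(E_2)-\tfrac{r_1r_2}{2r}\xi^2,$$
$$-\chi(E_1,E_2)=r_1r_2\big(\Delta(E_1)+\Delta(E_2)-\tfrac12\xi^2+\tfrac12\xi\cdot K_{\tilde S}-\chi(\mathcal O)\big).$$
Bogomolov's inequality gives $\Delta(E_i)\ge0$ (see [HL, §7.3], which covers $t=0$). The intersection form is negative definite on $H_t^\perp$, uniformly in $t$. Hence $\operatorname{ext}^1(E_1,E_2)\ge\epsilon c-\mathrm{const}$, for a constant $\epsilon>0$.

The numbers $\operatorname{ext}^2(E_i,E_j)$ are bounded independently of $c$ and $t$. Indeed, let $V$ be the subsheaf generated by the global sections of the semistable sheaf $\mathcal Hom(E_j,E_i\otimes\omega_{\tilde S})$. Then $\det V$ is effective of bounded $H_t$-degree, hence of bounded $H_0$-degree. So $h^0(\det V)$ is bounded. By Cramer's rule, $V$ embeds in $(\det V)^{\oplus\operatorname{rk}V}$.

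It follows that $\operatorname{Ext}^1(E,E)_0\to\operatorname{Ext}^1(E_1,E_2)$ has bounded corank. By generic smoothness, the tangent space of our locus at a general point lies in the kernel of such a map. So the locus is negligible.

For fixed $c$, the first formula leaves only finitely many classes $\xi$. Thus all sheaves in $\mathcal N_c$ are $H_t$-stable for one small $t>0$, which proves the first assertion of the lemma.

*Second kind: $E\in\tilde{\mathcal M}_c$, and $\mathcal End_0(E^{**})\otimes\omega_{\tilde S}$ has a nonzero section with a pole along $D$.* For fixed $k$, poles of order $\le k$ occur on a negligible locus, by Theorem 2.2(2).

A pole of order $k'>k$ gives a nonzero section of $\mathcal End(E^{**}|_D)(-k'-1)$. Then $E|_D$ has an invertible quotient of degree $\le-k/r$. This condition has codimension $\ge k/r$ in $\mathcal Coh$, and $\tilde{\mathcal M}_c\to\mathcal Coh$ is smooth outside a negligible locus. As $k$ is arbitrary, we are done. ∎

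Let $\Theta\subset\mathcal N_c$ be the determinantal divisor where $H^*(E|_D(-1))\ne0$. Then $\mathcal O(-\Theta)=\det\Phi(\mathcal O_D(-1))$. Its complement consists of the sheaves that are trivial on $D$. So pullback identifies $\mathcal M_c\setminus\partial_z$ with $\mathcal N_c\setminus\Theta$.

**Lemma 5.4.** *The pair $(\mathcal N_c,\Theta)$ is log canonical.*

*Proof.* It suffices to work on $\mathcal Coh$. Smooth charts are given by resolutions $\mathcal O(-a-1)^{ra}\to\mathcal O(-a)^{ra+r}$ with $a\gg0$. After choosing a coordinate $t$ on $\mathbb P^1$, we may take the matrix in the form $\binom{t-A}{v}$, where $A$ has size $ra\times ra$ and $v$ has size $r\times ra$. In these charts $\Theta$ has the equation
$$\det(v;\,vA;\,\dots;\,vA^{a-1})=0.$$
By homogeneity, it suffices to work at the origin. Log canonical thresholds do not increase under restriction to smooth subvarieties [La, §9.5]. On block diagonal matrices, the equation becomes a product of $r$ copies of the equation $f_a$ for $r=1$, in separate variables. So we may assume that $r=1$.

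Blow up $\{v=0\}$. Since $f_a$ has degree $a$ in $v$, the exceptional divisor has coefficient $1$ in the crepant pullback. Using $\mathrm{GL}_a$, write $v=ue_1$. Then $f_a=\pm u^af_{a-1}(A',v')$, where $A'$ is the lower right block of $A$ and $v'$ is its first row with the first entry removed. We conclude by induction on $a$. ∎

**Lemma 5.5.** *There is a smooth stack $W$ with proper morphisms $g\colon W\to\mathcal M_c$ and $h\colon W\to\mathcal N_c$ such that:*

- *both are isomorphisms over the common open substack, and the two preimages of this substack coincide;*
- *the complement $D_W$ of this preimage is a normal crossing divisor;*
- *the two universal sheaves agree on $(S\setminus z)\times W$.*

*Proof.* Consider the stack of triples $(E,\tilde E,\psi\colon\varpi^*E\to\tilde E)$, which is affine over $\mathcal M_c\times\mathcal N_c$. Let $W_0$ be the closure of the common open substack in it.

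We check the valuative criterion for both projections. We may assume that the generic fibre is locally free, and then the families are reflexive on the total space. Given $E$, put $\tilde E=(\varpi^*E)^{**}$. Given $\tilde E$, put $E=(\varpi_*\tilde E)^{**}$. These are flat families with torsion-free special fibre. The two constructions are inverse to each other, since reflexive sheaves are determined in codimension one. They change nothing over $S\setminus z$.

So $W_0$ is proper over both stacks, and $\psi$ is an isomorphism off $D$ at each point of $W_0$. Take for $W$ a log resolution of $W_0$. ∎

*Proof of Theorem 5.2.* Rational singularities are Du Bois [Ko], and so is the reduced boundary of a log canonical pair [KK]. By Schwede's characterization of Du Bois subvarieties of a smooth variety [Sc], this means that
$$\mathbf Rg_*\mathcal O(-D_W)=I_{\partial_z},\qquad\mathbf Rh_*\mathcal O(-D_W)=\mathcal O(-\Theta).$$
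The support of $\mathcal F$ misses $z$, so the projection formula gives
$$\mathbf R\Gamma(\mathcal M_c,\mathcal F\otimes I_{\partial_z})\cong\mathbf R\Gamma\big(\mathcal N_c,\mathcal F\otimes\det\Phi(\mathcal O_D(-1))\big).$$
By Lemma 5.3, we may replace $\mathcal N_c$ by $\tilde{\mathcal M}_c$ in any fixed range of degrees. Since $D\cdot H_1=1$, Theorem 1.2 for $\tilde S$ applies. ∎

## 6. Proof of the main results

### 6.1. Fourier–Mukai kernels

For tuples $A=(A_1,\dots,A_b)$ and $B=(B_1,\dots,B_a)$, put
$$F_c(A,B)=\mathbf R\mathrm{Hom}\Big(\bigotimes_j\Phi(A_j),\bigotimes_i\Phi(B_i)\Big).$$
Let $\mathcal K^{b,a}_c$ be the pushforward to $S^b\times S^a$ of $(\mathcal U^\vee)^{\boxtimes b}\boxtimes\mathcal U^{\boxtimes a}$. By Grothendieck duality, $F_c(A,B)$ is the cohomology of $\mathcal K_c^{b,a}$ tensored with the complexes $A_j^\vee\otimes\omega[2]$ and $B_i$. For skyscraper sheaves, it is a derived fibre of $\mathcal K^{b,a}_c$.

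The identity of $\mathcal U$ gives a morphism $\Delta_*\omega^{-1}[-2]\to\mathcal K_c^{1,1}$, which induces the action of $\Phi$ on morphisms. Taking products yields an $\mathfrak S_a\times\mathfrak S_a$-equivariant morphism
$$\kappa\colon\mathbf R\Gamma(\mathcal M_c,\mathcal O)\otimes\bigoplus_{\sigma\in\mathfrak S_a}\boxtimes_j\big(\Delta_*\omega^{-1}[-2]\big)_{j,\sigma(j)}\longrightarrow\mathcal K^{a,a}_c.$$

**Proposition 6.1.** *For $a>b$, the complex $\mathcal K_c^{b,a}$ is asymptotically zero. The morphism $\kappa$ is an asymptotic isomorphism.*

Coherent sheaves on $S$ have Tor-amplitude in $[-2,0]$, so this implies parts (2) and (3) of Theorem 1.1.

*Proof.* We use induction on $b$, for all $a\ge b$. By Lemma 2.4(2), it suffices to treat $A_j=\mathcal O_{y_j}$ and $B_i=\mathcal O_{x_i}$. For $a\ge1$, consider the map
$$w\colon W_c:=\bigoplus_{j=1}^b\mathbf R\mathrm{Hom}(A_j,B_1)\otimes F_c(A\setminus A_j,B\setminus B_1)\longrightarrow F_c(A,B).$$
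By induction, it suffices to show that $w$ is an asymptotic isomorphism.

On $\mathcal Z_z$, write $\Phi'=p_+^*\Phi$ and $\Phi=p_-^*\Phi$. There are triangles
$$\Phi'(A_j)\to\Phi(A_j)\to\mathcal L\otimes A_j|_z.$$
So $P'=\bigotimes_j\Phi'(A_j)$ has a finite filtration, with graded pieces
$$P_J=\mathcal L^{|J|}\otimes\bigotimes_{j\in J}A_j|_z[-1]\otimes\bigotimes_{j\notin J}\Phi(A_j),\qquad J\subset\{1,\dots,b\}.$$
Its top quotient is $P_\emptyset$.

*Step 1: stabilization maps.* Let $J\ne\emptyset$. By Lemma 5.1, $\mathbf R\mathrm{Hom}(P_J,\bigotimes_i\Phi(B_i))$ is either zero or a sum of shifted direct summands of a complex $F_c$ with $b-r$ sources and $a$ targets. By induction it is asymptotically zero.

Hence, for every $z$, the map $F_c(A,B)\to\mathbf R\mathrm{Hom}(P',\bigotimes_i\Phi(B_i))$ is an asymptotic isomorphism. In any fixed range of degrees we therefore obtain
$$\mathrm{st}_z\colon F_{c+1}(A,B)\to\mathbf R\mathrm{Hom}\Big(P',\bigotimes_i\Phi(B_i)\Big)\xleftarrow{\ \sim\ }F_c(A,B).$$

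*Step 2: every $\mathrm{st}_z$ is an asymptotic isomorphism.* The stacks $\mathcal Z_z$ form a smooth family over $S$. By Lemma 2.4(2), Step 1 holds in this family. So the maps $H^i(\mathrm{st}_z)$ are the fibres of a morphism
$$H^i(F_{c+1})\otimes\mathcal O_S\to H^i(F_c)\otimes\mathcal O_S.$$
As $S$ is proper and connected, they do not depend on $z$.

Among $a+b+1$ points fixed in advance, one differs from all the $x_i$ and $y_j$. For this point, $\mathrm{st}_z$ is the map of Theorem 5.2.

*Step 3: the choice $z=x_1$.* Let $\mathcal V$ be the fibre of $\mathcal U_z\to\mathcal L$, and put $T=\bigotimes_{i\ge2}\Phi(B_i)$. The map $\Phi'(\mathcal O_z)\to\mathcal U_z$ factors naturally through $\mathcal V$. So $\mathrm{st}_z$ factors through a map
$$\gamma\colon F_{c+1}(A,B)\to G:=\mathbf R\mathrm{Hom}(P',\mathcal V\otimes T).$$
By Step 2, $\gamma$ is injective on cohomology in any fixed range, for $c\gg0$.

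Lemma 5.1 gives $\mathbf Rp_{-*}\mathcal V=0$ and $\mathbf Rp_{-*}(\mathcal V\otimes\mathcal L^{-1})=\mathcal O[-1]$. For $|J|\ge2$, the contribution of $P_J$ to $G$ is built from complexes $F_c$ with $b-r$ sources and $a$ targets, or with $b-r-1$ sources and $a-1$ targets. These are asymptotically zero.

So only the pieces with $|J|=1$ contribute. Since $(A_j|_z)^\vee=\mathbf R\mathrm{Hom}(A_j,\mathcal O_z)$, they identify $G$ asymptotically with $W_c$.

*Step 4: the composite $\gamma w$.* Let $\phi\otimes f$ be a class in the $j$-th summand of $W_{c+1}$. By the definition of $\mathrm{st}_z(f)$, the class $\gamma w(\phi\otimes f)$ is the composite
$$P'\to\Phi'(A_j)\otimes\bigotimes_{i\ne j}\Phi(A_i)\xrightarrow{\ \Phi'(\phi)\otimes\mathrm{st}_z(f)\ }\mathcal V\otimes T.$$
The middle term has only the graded pieces $P_\emptyset$ and $P_{\{j\}}$. On $\mathcal L\otimes A_j|_z[-1]$, the map induced by $\Phi'(\phi)$ is $\phi$ followed by $\mathcal L[-1]\to\mathcal V$.

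Hence $\gamma w\colon W_{c+1}\to W_c$ equals $\pm1\otimes\mathrm{st}_z$ on each summand. By Step 2 for the shorter tuples, it is an asymptotic isomorphism. Since $\gamma$ is injective, both $\gamma$ and $w$ are asymptotic isomorphisms. ∎

### 6.2. The structure sheaf

For a smooth variety $Y$, put $\bar H^i(Y)=H^i(\bar Y,\mathcal O)$, where $\bar Y$ is a smooth compactification. This is a contravariant functor. It is birationally invariant and $\mathbb A^1$-invariant, and dominant maps induce injections.

For $c\gg0$ we have $\bar H^i(M_c^\circ)=H^i(M_c^\circ,\mathcal O)$. Indeed, let $\nu\colon\bar M\to M_c$ be a resolution that is an isomorphism over $M_c^\circ$. By Grauert–Riemenschneider vanishing, $\mathbf R\nu_*\mathcal O$ is the Grothendieck dual of the sheaf $\nu_*\omega_{\bar M}$, up to the shift by $\dim M_c$. So its local cohomology along $M_c\setminus M_c^\circ$ vanishes below the codimension.

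*Proof of Theorem 1.1(1).* Fix $i$. Choose $c$ so large that the preceding equality holds, and all maps $\mathrm{st}_z$ on $H^i(\mathcal O)$ are bijective, from $c$ onwards. Fix a locally free $F\in\mathcal M_c$. The rational map $\xi\mapsto F_\xi$ from $\mathbb P(F)^n$ to $M^\circ_{c+n}$ induces
$$\theta\colon H^i(M^\circ_{c+n},\mathcal O)\to H^i(S^n,\mathcal O)^{\mathfrak S_n}.$$
For $n\ge i$, the target is the degree $i$ part of the algebra in the theorem. It suffices to show that $\theta$ is bijective for $n\gg0$.

For $\eta\in H^j(S,\mathcal O_S)$ with $j=1,2$, the class $\pi_{M*}(\operatorname{ch}_2(\mathcal U)\cup\eta)$ lies in $H^j(\mathcal M_{c+n},\mathcal O)$. It pulls back to $-\sum_k\mathrm{pr}_k^*\eta$. These sums generate the invariant algebra, so $\theta$ is surjective.

For injectivity we adapt a construction of Gieseker and Li [GL]. Take a family of bundles $E_t$ over a smooth variety $T$ dominating $M_c^\circ$. For $m\gg0$, and after an étale base change of $T$, there are sequences
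$$0\to\mathcal O(-mH)^{r-1}\to E_t\to I_{Z_t}\otimes\Lambda((r-1)mH)\to0,$$
and a similar sequence for $F$ with subscheme $Z_F$. The schemes $Z_t$ and $Z_F$ may be taken reduced, disjoint and with ordered points. They have the same length $n_0$.

Add a fixed set $Z'$ of $n-n_0$ further points, and pull both extensions back to $I_{Z_t\cup Z_F\cup Z'}$. This gives subsheaves $E'_t\subset E_t$ and $F'_t\subset F$ of colength $n$. Interpolating linearly between the two extension classes gives a family over $T\times\mathbb A^1$. On an open set containing $T\times\{0,1\}$, it maps to $M^\circ_{c+n}$.

So the families $E_t'$ and $F'_t$ induce the same map on $\bar H^i$. The map induced by $F'_t$ factors through $\theta$. The family $E'_t$ is obtained from $E_t$ by $n$ Hecke modifications at fixed points. So the map it induces is a composite of $n$ stabilization maps, followed by the injection $\bar H^i(M_c^\circ)\to\bar H^i(T)$. Hence $\theta$ is injective. ∎

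### 6.3. Polyvector fields and forms

*Proof of Theorem 1.4.* Let $\mathcal A$ be $\mathcal O_S$ or $\omega$, and put $\mathbb E=\mathbf R\pi_{M*}(\mathbf R\mathcal Hom(\mathcal U,\mathcal U)\otimes\mathcal A)$. The trace splits $\mathbb E$ as the sum of $H^*(S,\mathcal A)\otimes\mathcal O$ and, respectively, $T[-1]$ or $\Omega^1[-1]$. By the Künneth formula,
$$\mathbf R\Gamma(\mathcal M_c,\mathbb E^{\otimes p})=\mathbf R\Gamma(S^p,\Delta^*\mathcal K_c^{p,p}\otimes\mathcal A^{\boxtimes p}).$$
By Proposition 6.1, this is asymptotically a sum over $\sigma\in\mathfrak S_p$, on which $\mathfrak S_p$ acts by conjugation.

The term indexed by $\sigma$ is computed as for the Hochschild homology of symmetric powers (compare [BFK]). It involves the derived intersection of the graph of $\sigma$ with the diagonal, which is a product over the cycles of $\sigma$. For a cycle of length $l$, this intersection is the derived self-intersection of the diagonal of $S$. By Hochschild–Kostant–Rosenberg, its structure sheaf is $\bigoplus_i\Omega^i_S[i]$.

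The cyclic group acts trivially on these sheaves, because the excess bundle is the invariant part of $(\Omega_S^1)^{\oplus l}$. It also acts trivially on the restriction of $(\mathcal A\otimes\omega^{-1}[-2])^{\boxtimes l}$ to the small diagonal.

Taking invariants, $\bigoplus_pH^*(\operatorname{Sym}^p\mathbb E)$ is asymptotically the tensor product of $H^*(\mathcal M_c,\mathcal O)$ with the graded symmetric algebra on the spaces
$$H^j\big(S,\Omega_S^i\otimes(\mathcal A\otimes\omega^{-1})^l\big),\qquad l\ge1.$$
Such a space has symmetric degree $l$ and cohomological degree $2l-i+j$.

Removing the trace summand removes the generators with $(l,i)=(1,2)$. By Theorem 1.1(1), the factor $H^*(\mathcal M_c,\mathcal O)$ adds those with $l=i=0$ and $j>0$. Now use $\operatorname{Sym}^p(T[-1])=\wedge^pT[-p]$, and likewise for $\Omega^1$. Substituting $l=i+k-1$ gives (1.3).

On the other hand, Fu's theorem [Fu, Theorem 1.1] states that
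$$\bigoplus_{n,p,q}H^{p,q}(\operatorname{Hilb}^nS,L_n)\,x^py^qt^n\cong\operatorname{Sym}^\bullet\Big(\bigoplus_{k\ge1}\bigoplus_{i,j}H^{i,j}(S,L^k)\,x^{i+k-1}y^{j+k-1}t^k\Big).$$
Take $L=\mathcal O_S$ for forms. For polyvector fields take $L=\omega^{-1}$, and use $\wedge^pT\cong\Omega^{2n-p}\otimes L_n$. In both cases the limit as $n\to\infty$ is (1.3). ∎

## 7. Deformation theory

### 7.1. Comparing deformations through a kernel

Let $X$ and $Y$ be smooth varieties. Let $\mathcal W$ be a perfect complex of nonzero rank on $X\times Y$, possibly twisted by a gerbe with finite abelian band. After twisting further by a root of its determinant, we may assume that $\det\mathcal W$ is trivialized. These gerbes extend uniquely over infinitesimal thickenings.

Put $\mathcal E=\mathbf R\mathcal Hom(\mathcal W,\mathcal W)_0$. Let $\operatorname{Def}(X,Y,\mathcal W)$ be the functor of simultaneous deformations of $X$, $Y$ and $\mathcal W$ with its trivialized determinant.

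**Lemma 7.1.** *Suppose that:*

- *$R^i\pi_{X*}\mathcal E=0$ for $i\le0$;*
- *the Kodaira–Spencer map $T_X\to R^1\pi_{X*}\mathcal E$ is an isomorphism;*
- *$H^0(X,R^2\pi_{X*}\mathcal E)=0$.*

*Then $\operatorname{Def}(X,Y,\mathcal W)\to\operatorname{Def}(Y)$ is an isomorphism.*

*Proof.* Let $A'\to A$ be a small extension. Suppose that we are given a triple over $A$ and a lifting of $Y_A$ to $A'$. We use the standard obstruction theory for perfect complexes [Lie, HT].

An affine open $O\subset X$ has a lifting to $A'$, which is unique up to isomorphism. The obstruction to lifting $\mathcal W$ over it lies in $H^0(O,R^2\pi_{X*}\mathcal E)$. These obstructions glue to a global section, so they vanish.

The liftings of $\mathcal W$ over $O$ have no infinitesimal automorphisms, and they form a torsor under $H^0(O,R^1\pi_{X*}\mathcal E)$. The infinitesimal automorphisms $H^0(O,T_X)$ of the lifting of $O$ act on this torsor through the Kodaira–Spencer map, hence simply transitively.

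So the pair consisting of a lifting of $O$ and a lifting of $\mathcal W$ is unique up to unique isomorphism. There are no negative Ext groups, so these pairs glue. The lemma follows by induction on the length of $A$. ∎

*Proof of Theorem 1.3.* Put $\mathcal E=\mathbf R\mathcal Hom(\mathcal U,\mathcal U)_0$, so that $\mathbf R\pi_{M*}\mathcal E=T[-1]$. Restrict Proposition 6.1, for $a=b=1$, to the diagonal. We have
$$\Delta^*\Delta_*\omega^{-1}[-2]\cong\mathcal O_S\oplus T_S[-1]\oplus\wedge^2T_S[-2],$$
and the first summand maps to the identity of $\mathcal U$. We obtain an asymptotic isomorphism
$$\mathbf R\Gamma(\mathcal M_c,\mathcal O)\otimes\big(T_S[-1]\oplus\wedge^2T_S[-2]\big)\longrightarrow\mathbf R\pi_{S*}\mathcal E.\tag{7.1}$$
Taking cohomology on $S$ gives (1.2).

In degree one, the fibre of (7.1) at $x$ is $\Phi\colon\operatorname{Ext}^1(\mathcal O_x,\mathcal O_x)\to\operatorname{Ext}^1(\mathcal U_x,\mathcal U_x)_0$. This is the Kodaira–Spencer map. In degree two, (7.1) gives
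$$R^2\pi_{S*}\mathcal E\cong\wedge^2T_S\ \oplus\ T_S\otimes H^1(S,\mathcal O_S).$$

Next we show that $\operatorname{Def}(M_c)=\operatorname{Def}(M_c^\circ)$. By Theorem 2.2, the stack of semistable sheaves has the expected dimension for $c\gg0$. So it is a local complete intersection, and the complement of $\mathcal M_c$ in it is negligible. Its local cohomology along this complement thus vanishes in low degrees. The same holds for its good quotient $M_c$, which therefore has depth $\ge3$ along $M_c\setminus M_c^\circ$. Under this depth condition, restriction is an isomorphism of deformation functors [Ar].

(1) Lemma 7.1 with $X=M_c^\circ$ and $Y=S$ gives $\operatorname{Def}(M_c^\circ,S,\mathcal U)\cong\operatorname{Def}(S)$. This defines the morphism $\operatorname{Def}(S)\to\operatorname{Def}(M_c)$. If (1.1) holds, Lemma 7.1 also applies with $X=S$ and $Y=M_c^\circ$, so the morphism is an isomorphism. If (1.1) fails, the tangent spaces have different dimensions by (1.2).

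(2) Suppose first that $p_g=0$. Let $\mathcal I$ be the universal ideal sheaf. On $M_c^\circ\times\operatorname{Hilb}^nS$, let $\mathcal W$ be the pushforward of $\mathcal U\otimes\mathcal I$ along $S$. Its rank $\chi(E)-rn$ is negative for $c\gg0$.

Over a point $I_Z$ of the Hilbert scheme, $\mathcal W$ is $\Phi(I_Z)$. Over a point $E$ of $M_c^\circ$, it is the transform of $E$ by $\mathcal I$. The first functor is fully faithful in low degrees by Proposition 6.1 and Theorem 1.1(1). The second is fully faithful by [KS, Theorem 1.2].

Hence, for either projection and in degrees $\le2$, the relative Ext sheaves of $\mathcal W$ are those of the universal sheaf $\mathcal I$ or $\mathcal U$. This identification respects Kodaira–Spencer maps. Since $p_g=q=0$, these sheaves are $\mathcal O$, $T$ and $0$. So Lemma 7.1 applies in both directions.

If $p_g>0$ and $H^0(\omega^{-1})=0$, the claim follows from (1) and [Fa]. In the remaining case $S$ is a K3 surface. Then $M_c$ is a projective symplectic variety whose singular locus has codimension $\ge4$, so its deformations are unobstructed [Na]. By (1.2), $\operatorname{Def}(M_c)$ is smooth of dimension $21$, as is $\operatorname{Def}(\operatorname{Hilb}^nS)$. ∎

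### 7.2. Examples

In each example, $c$ is sufficiently large.

- If $S\subset\mathbb P^3$ is a smooth quintic, then $M_c$ has no vector fields, and $\operatorname{Def}(M_c)$ is smooth of dimension $40$, in every rank.
- If $S$ is a rigid surface of general type, then $M_c$ is rigid. If $S$ is an obstructed surface of general type, then $M_c$ has the same obstructions.
- If $S$ is a del Pezzo surface, then $H^2(M_c^\circ,T)=0$. So $\operatorname{Def}(M_c)$ is smooth, with tangent space $H^1(T_S)\oplus H^0(\omega^{-1})$. For $\mathbb P^2$ this has dimension $10$. Some lower bound on $c$ is necessary, because there are rigid moduli spaces of sheaves on $\mathbb P^2$ [BBFPR].
- If $S$ is bielliptic, then $M_c$ has exactly one more first-order deformation than $S$.

## 8. Final remarks and questions

All our results concern a fixed range of degrees and large $c$, and we have not made the bounds effective. For irregular surfaces that violate (1.1), we determine the tangent and obstruction spaces of $\operatorname{Def}(M_c)$, but not its equations.

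**Question 8.1.** Does $\operatorname{Def}(M_c)\cong\operatorname{Def}(\operatorname{Hilb}^nS)$ hold for these surfaces as well, when $c$ and $n$ are large?

**Question 8.2.** Can $c_0$ in Theorem 1.1 be taken linear in $a+d$?

## References

[Ad] N. Addington, *New derived symmetries of some hyperkähler varieties*, Algebr. Geom. 3 (2016).

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of algebraic curves I*, Springer, 1985.

[Ar] M. Artin, *Lectures on deformations of singularities*, Tata Institute, 1976.

[BBFPR] P. Belmans, A.-M. Brecan, H. Franzen, G. Petrella, M. Reineke, *Rigidity and Schofield's partial tilting conjecture for quiver moduli*, arXiv:2311.17003.

[BFK] P. Belmans, L. Fu, A. Krug, *Hochschild cohomology of Hilbert schemes of points on surfaces*, arXiv preprint, 2023.

[BFR] P. Belmans, L. Fu, T. Raedschelders, *Hilbert squares: derived categories and deformations*, Selecta Math. 25 (2019).

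[CW] I. Coskun, M. Woolf, *The stable cohomology of moduli spaces of sheaves on surfaces*, J. Differential Geom. 121 (2022).

[EL] G. Ellingsrud, M. Lehn, *Irreducibility of the punctual quotient scheme of a surface*, Ark. Mat. 37 (1999).

[Fa] B. Fantechi, *Deformation of Hilbert schemes of points on a surface*, Compositio Math. 98 (1995).

[FL] W. Fulton, R. Lazarsfeld, *On the connectedness of degeneracy loci and special divisors*, Acta Math. 146 (1981).

[Fu] L. Fu, *Twisted Hodge groups and deformation theory of Hilbert schemes of points on surfaces via Hodge modules*, arXiv preprint, December 2024.

[GL] D. Gieseker, J. Li, *Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces*, J. Differential Geom. 40 (1994); *Moduli of high rank vector bundles over surfaces*, J. Amer. Math. Soc. 9 (1996).

[Hi] N. Hitchin, *Deformations of holomorphic Poisson manifolds*, Mosc. Math. J. 12 (2012).

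[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge, 2010.

[HT] D. Huybrechts, R. Thomas, *Deformation-obstruction theory for complexes via Atiyah and Kodaira–Spencer classes*, Math. Ann. 346 (2010).

[Ke] G. Kempf, *On the collapsing of homogeneous bundles*, Invent. Math. 37 (1976).

[KK] J. Kollár, S. Kovács, *Log canonical singularities are Du Bois*, J. Amer. Math. Soc. 23 (2010).

[Ko] S. Kovács, *Rational, log canonical, Du Bois singularities: on the conjectures of Kollár and Steenbrink*, Compositio Math. 118 (1999).

[KS] A. Krug, P. Sosna, *On the derived category of the Hilbert scheme of points on an Enriques surface*, Selecta Math. 21 (2015).

[La] R. Lazarsfeld, *Positivity in algebraic geometry II*, Springer, 2004.

[Li] J. Li, *The first two Betti numbers of the moduli spaces of vector bundles on surfaces*, Comm. Anal. Geom. 5 (1997).

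[Lie] M. Lieblich, *Moduli of complexes on a proper morphism*, J. Algebraic Geom. 15 (2006).

[MM] E. Markman, S. Mehrotra, *Integral transforms and deformations of K3 surfaces*, arXiv:1507.03108.

[Na] Y. Namikawa, *Deformation theory of singular symplectic $n$-folds*, Math. Ann. 319 (2001).

[Ne] A. Neguț, *Shuffle algebras associated to surfaces*, Selecta Math. 25 (2019).

[NR] M. S. Narasimhan, S. Ramanan, *Deformations of the moduli space of vector bundles over an algebraic curve*, Ann. of Math. 101 (1975).

[NY] H. Nakajima, K. Yoshioka, *Instanton counting on blowup I*, Invent. Math. 162 (2005).

[OG] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).

[Re] F. Reede, *The Fourier–Mukai transform of a universal family of stable vector bundles*, arXiv:2009.04907.

[Sc] K. Schwede, *A simple characterization of Du Bois singularities*, Compositio Math. 143 (2007).

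[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.

[vdK] W. van der Kallen, *Homology stability for linear groups*, Invent. Math. 60 (1980).
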